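\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\KL}{KL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Ind}{\mathbf{1}}

\title{Accelerated Gradient Descent Is Round-Optimal\\ for Private and Distributed Learning}
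\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Protocols that minimize a convex loss over data held by many users consult those users many times.
The known lower bounds on the number of rounds either restrict users to answering gradient-like queries, or stop at one round.
We study arbitrary protocols, constrained only by local differential privacy or by message length.
Our main result is that, in high dimension, no such protocol uses asymptotically fewer rounds than accelerated gradient descent, even with subexponentially many users and subexponentially long messages.
Reaching excess loss $\alpha$ takes $\Theta(1/\alpha)$ rounds for Lipschitz losses, $\Theta(1/\sqrt{\alpha})$ rounds for smooth losses, and $\Theta(\sqrt{\kappa}\log(1/\alpha))$ rounds at condition number $\kappa$ when $\alpha\le\kappa^{-3}$.
By applying the connection between low-degree tests and statistical queries one round at a time, we also show that privately minimizing the hinge loss with polynomially many users takes polynomially many rounds.
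As corollaries, we obtain the same bounds for statistical query algorithms, and the bounds for general losses for two machines with unrestricted messages.
\end{abstract}

\tableofcontents

\section{Introduction}

Much of distributed learning follows one pattern.
A server announces a model, users report something about how that model fits their data, and the server updates the model.
Each repetition is a \emph{round}, and rounds are expensive, since each one waits on a large population of slow devices.
The server cannot simply collect the data, because the reports must be private or short.
It is natural to hope that cleverer reports, or many more users, could replace most of the rounds.

The main evidence against this hope comes from oracle lower bounds.
If users only evaluate their loss, its gradient, or its proximal map at points chosen by the server, then many rounds are needed \cite{Nem94,WS16,STU17,WWSMS18}.
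The same holds if iterates are confined to the span of certain local computations \cite{AS15}.
However, a user knows its whole loss function and can report any feature of it.
The hard instances behind these bounds are built from a short list of hidden vectors, and a user who holds those vectors can announce them in the first round.

For this reason, the question of Smith, Thakurta and Upadhyay \cite{STU17}, of how much interaction private learning requires, has been hard to answer for general protocols.
Dagan and Feldman \cite{DF20} proved that one round is not enough.
To our knowledge, it has remained possible that two rounds and polynomially many users suffice for every convex problem.
We ask:
\begin{quote}
\emph{How many rounds does convex optimization need when users may send arbitrary private, or arbitrary short, messages?}
\end{quote}

We answer this question up to constant factors for the three standard classes of convex losses in high dimension.
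We also prove a polynomial lower bound for linear models.
Our starting point is the work of Brennan, Bresler, Hopkins, Li and Schramm \cite{BBHLS21}, who showed that a signal invisible to low-degree polynomials is, under mild conditions, invisible to all statistical queries.
We hide each step of a long convex chain in this sense, so that it becomes visible only after the previous step has been found.

\subsection{Convex Optimization and Models of Interaction}

\paragraph{Stochastic Convex Optimization.}
A \emph{loss} is a known function $\ell(w;x)$ of a parameter $w\in\R^d$ and a sample $x$, convex in $w$.
An unknown distribution $D$ over samples defines $F(w)=\E_{x\sim D}\ell(w;x)$.
The goal is to output a point $\hat w$ in the Euclidean unit ball $B_d$ with small \emph{excess loss} $F(\hat w)-\min_{B_d}F$.
We consider three classes, each defined by a condition on $\ell(\cdot\,;x)$ for every $x$.
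\begin{itemize}
\item \emph{Lipschitz:} $\ell(\cdot\,;x)$ is $1$-Lipschitz.
\item \emph{Smooth:} its gradient is $1$-Lipschitz, and has norm at most $2$ on $B_d$.
\item \emph{Smooth and $\mu$-strongly convex:} in addition, $\ell(w;x)-\frac{\mu}{2}\|w\|^2$ is convex. The condition number is $\kappa=1/\mu$.
\end{itemize}

\paragraph{Protocols.}
There are $n$ users, who hold independent samples $x_1,\ldots,x_n\sim D$.
In each of $R$ rounds, all users simultaneously post a message, possibly empty, from a countable set.
A message may depend on the user's sample, its private coins, public coins, and all messages from earlier rounds.
The output is a function of the transcript.
There is no limit on computation, and a user may speak in every round.

For a transcript $\pi$ of some initial rounds, let $p_i(\pi\mid x)$ be the probability that user $i$, holding $x$ and shown the other users' messages in $\pi$ round by round, posts its own messages in $\pi$.

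\begin{definition}[Budget]
A protocol is \emph{$\eps$-locally private} if $p_i(\pi\mid x)\le e^{\eps}p_i(\pi\mid x')$ for all $i,\pi,x,x'$.
It is a \emph{$b$-bit protocol} if each user sends at most $b$ bits in total, with the length of each message determined by the earlier rounds.
It has \emph{budget $b$} if it is $b$-locally private or is a $b$-bit protocol.
\end{definition}

The first condition is fully interactive local differential privacy \cite{KLNRS11,JMNR19}.

\subsection{Our Results}

Throughout, $C$ and $c$ denote sufficiently large and sufficiently small positive absolute constants.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $R,n\ge1$ and $b\ge0$, and put $\Lambda=\log(2nR(b+1))$.
In each case below, there is a loss in the stated class with the following property.
For every $R$-round protocol with $n$ users and budget $b$, there is a distribution on which the output has excess loss at least $\alpha$ with probability at least $0.9$.
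\begin{enumerate}
\item Lipschitz losses, with $\alpha=\frac{1}{14R}$, whenever $d\ge CR^3\Lambda$.
\item Smooth losses, with $\alpha=\frac{1}{400R^2}$, whenever $d\ge CR^3\Lambda$.
\item Smooth and $\mu$-strongly convex losses, $\mu\le\frac12$, with $\alpha=\frac{\mu}{512R}e^{-6R\sqrt{\mu}}$, whenever $d\ge CR^3\alpha^{-2}(\Lambda+\log\frac1\alpha)$.
\end{enumerate}
\end{theorem}

The number of users and the budget enter only through their logarithms.
Once $d$ is a large enough polynomial in $1/\alpha$, both may be as large as $\exp(d^{c})$.
The bounds are matched by standard methods, recalled in Appendix~\ref{app:upper}.

\begin{fact}\label{fact:upper}
For $0<\eps\le1$, there are $\eps$-locally private $1$-bit protocols that reach excess loss $\alpha$ with probability $0.9$ in $O(1/\alpha)$, $O(1/\sqrt\alpha)$ and $O(\mu^{-1/2}\log(1/\alpha))$ rounds for the three classes.
They use polynomially many users in $d$, $1/\alpha$, $1/\eps$ and, in the last case, $1/\mu$.
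\end{fact}

So in high dimension these three quantities are the round complexities of the three classes, the last one for $\alpha\le\mu^3$.

\paragraph{Linear Models.}
The loss in Theorem~\ref{thm:main} is built from the distance to a polytope with $\poly(n,R,b)$ facets.
One might suspect that the losses used in practice are easier.
Our second theorem shows that polynomially many rounds are still needed when a sample is a single labeled point.

A distribution over $(x,y)\in B_d\times\{\pm1\}$ has \emph{margin $\gamma$} if some unit vector $w^*$ satisfies $y\ip{w^*,x}\ge\gamma$ always.
The \emph{error} of $w$ is $\Pr[\sgn\ip{w,x}\ne y]$, where $\sgn 0=1$.

\begin{theorem}[Linear Models]\label{thm:linear}
Let $\gamma\le c$, $d\ge1/\gamma$ and $R\le\gamma^{-c}$, and suppose that
\[
b+\log n\le c\cdot\frac{\log^2(1/\gamma)}{\log\big(R\log(1/\gamma)\big)}.
\]
For every $R$-round protocol with $n$ users and budget $b$ that outputs a vector $\hat w\in\R^d$, there is a distribution with margin $\gamma$ on which $\hat w$ has error at least $\gamma$ with probability at least $0.9$.
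\end{theorem}

In particular, if $ne^{b}\le\gamma^{-K}$ for a constant $K\ge1$, then $R\ge\gamma^{-\Omega(1/K)}$.
The same bound holds for minimizing the hinge loss (Corollary~\ref{cor:hinge}).

\begin{remark}[Protocols Versus Gradient Oracles]
For Lipschitz losses in high dimension, algorithms making polynomially many parallel gradient queries need $\Omega(1/\alpha^2)$ rounds, up to logarithmic factors \cite{Nem94,BS18}.
That bound is false for protocols, since each user can smooth its own loss before reporting.
Theorem~\ref{thm:main} says that smoothing is the only improvement available.
\end{remark}

\begin{remark}[What Is Not Settled]
Theorem~\ref{thm:main} is tight in the number of rounds, but we do not know the smallest dimension in which it holds.
Theorem~\ref{thm:linear} is not tight: its exponent $\Omega(1/K)$ decays with the sample size, while the upper bound from Fact~\ref{fact:upper} does not.
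It concerns learners that output a halfspace with polynomially small error, and says nothing about other hypotheses or about constant error.
\end{remark}

\subsubsection{Overview of Techniques}

\paragraph{A Chain of Locks.}
Both theorems use a sequence of random keys $a_1,\ldots,a_L$.
Key $a_j$ specifies a direction in the $j$-th block of coordinates.
Write $\tau_j$ for the component of $w$ in that direction.
The loss penalizes $w$ unless $\tau_1$ is large and $\tau_j$ is nearly as large as $\tau_{j-1}$ for every $j$.
A good solution must therefore correlate with the last key.

The constraint linking $\tau_{j-1}$ to $\tau_j$ reaches the users through a \emph{lock}.
This is a distribution that depends on $(a_{j-1},a_j)$, but looks like a fixed null distribution to any report designed without knowledge of those keys.
No sample contains two consecutive locks, so no user can open two in a row.
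We show that the protocol then learns at most one key per round (Theorem~\ref{thm:chain}).

The difficulty is to build locks that are compatible with convexity.
The null distribution also produces constraints.
These decoys must be numerous enough to hide the real constraint, and yet the optimum must satisfy them.

\paragraph{Hiding Among Many Constraints.}
For general losses, a sample lists $N$ random constraints for each of its links, and one of them is overwritten by the real one.
A report can devote only a $1/N$ share of its information to each position in the list.
This is an entropic form of the samplewise-degree-one case of the boosting lemma of \cite{BBHLS21}.
A fixed point satisfies a random constraint except with exponentially small probability, so $N$ may be exponentially large.

\paragraph{Hiding in High Degree.}
For linear models a sample is a single constraint.
Mixing the real constraint with $N$ decoys would now divide its weight by $N$, and nothing would be gained.
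Instead we plant a Reed--Solomon codeword on hidden coordinates.
The zero codeword, which has probability $Q^{-k}$, produces the real constraint.
The optimum satisfies the constraints produced by all the other codewords.
Since codewords are $k$-wise independent, the lock matches its null distribution up to degree $k$.

We then follow \cite{BBHLS21}, and control all queries at once by a moment of the pairwise correlations $\ip{\ol P_u,\ol P_{u'}}-1$.
The low-degree part vanishes.
The high-degree part is attenuated because the hidden coordinates are random, as in their analysis of random restrictions.
A constraint of weight $Q^{-k}$ is thereby hidden from $Q^{\Omega(k^2)}$ users.

\subsubsection{Applications}

Section~\ref{sec:apps} derives three consequences.
Both theorems hold for statistical query algorithms with few rounds of adaptivity.
Theorem~\ref{thm:linear} gives a bound for the hinge loss.
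Finally, Theorem~\ref{thm:main} holds for two machines that each hold one convex function and exchange subexponentially many arbitrary bits.

\subsection{Prior Work}

\paragraph{Interaction in Private Learning.}
Kasiviswanathan et al.\ \cite{KLNRS11} showed that local privacy is equivalent to the statistical query model, and separated one round from two for a variant of parity.
Duchi, Jordan and Wainwright \cite{DJW13} analyzed locally private gradient descent.
Smith, Thakurta and Upadhyay \cite{STU17} initiated the study of rounds for private convex optimization, with lower bounds for algorithms that use only local information about the loss.
Daniely and Feldman \cite{DF19} treated one-round protocols for halfspaces with exponentially small margin.

The closest earlier result is that of Dagan and Feldman \cite{DF20}.
Using moment matching, they proved exponential lower bounds for one-round protocols for large-margin halfspaces and convex linear models.
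For linear models and $R=1$ their bound is stronger than Theorem~\ref{thm:linear}.
Multi-round lower bounds for arbitrary private protocols are known for pointer chasing \cite{JMR20}, building on its communication complexity \cite{NW93}.
Our chain is a convex form of pointer chasing.

\paragraph{Rounds in Distributed Optimization.}
Arjevani and Shamir \cite{AS15} proved multi-round bounds under a structural assumption on the iterates, and a one-round bound without it.
Woodworth and Srebro \cite{WS16} and Woodworth et al.\ \cite{WWSMS18} proved tight bounds for gradient and proximal oracles.
From these works we take the device of splitting Nesterov's chain function \cite{Nes04} into odd and even links.
Assadi, Karpov and Zhang \cite{AKZ19} proved unrestricted tradeoffs between rounds and communication for exactly solving low-dimensional linear programs, in a regime of at most logarithmically many rounds.

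\paragraph{Hiding Constructions.}
Feldman \cite{Fel16} used exponentially many nearly orthogonal directions inside one convex loss to study generalization.
Planting a pattern on hidden, randomly signed coordinates is the idea of Sherstov's pattern matrices \cite{She11}.
Bounded independence was used to defeat statistical queries for planted constraint satisfaction in \cite{FPV18}.

\paragraph{Organization.}
Section~\ref{sec:prelims} collects basic facts.
Section~\ref{sec:chain} proves the round lower bound for an abstract chain of locks.
Sections~\ref{sec:general} and~\ref{sec:linear} construct the two locks and prove Theorems~\ref{thm:main} and~\ref{thm:linear}.
Section~\ref{sec:apps} contains the applications.

\section{Preliminaries}\label{sec:prelims}

We write $P[\phi]=\E_{z\sim P}\phi(z)$ and $t_+=\max(t,0)$.
All sample spaces in our constructions are finite.
A positive function $\phi$ is \emph{$\eps$-flat} if $\max\phi\le e^\eps\min\phi$.
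Averaging over some of its arguments keeps a function $\eps$-flat.
We use Hoeffding's inequality in the form $\Pr[\sum_i\sigma_ic_i>\theta]\le\exp(-\theta^2/(2\sum_ic_i^2))$ for independent uniform signs $\sigma_i$.

\paragraph{Transcripts.}
Our hard instances do not depend on the public coins, so we may fix those coins.
If user $i$ draws its sample from $D^{(i)}$, a transcript $\pi$ has probability $\prod_iD^{(i)}[p_i(\pi\mid\cdot)]$.
Consequently:

\begin{fact}\label{fact:kernel}
Given the transcript $\pi$ of the first $r-1$ rounds, the messages of round $r$ are independent.
User $i$ posts $m$ with probability $D^{(i)}[\phi_m]/D^{(i)}[\psi]$, where $\psi=p_i(\pi\mid\cdot)$ and $\phi_m(x)$ is the probability that user $i$, holding $x$, posts its messages in $\pi$ and then posts $m$.
We have $\sum_m\phi_m=\psi$.
In an $\eps$-locally private protocol, each $\phi_m$ is either zero or $\eps$-flat.
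\end{fact}

It is enough to prove lower bounds for private protocols.

\begin{fact}\label{fact:budget}
A protocol with budget $b$ can be replaced by an $\eps$-locally private protocol, with $\eps=b+\ln(100n)$ and the same users and rounds, whose output differs by at most $0.01$ in total variation.
\end{fact}
\begin{proof}
Only $b$-bit protocols need an argument.
Let each user, with probability $1/(100n)$, send uniformly random bits throughout.
Then $2^{-b}/(100n)\le p_i(\pi\mid x)\le1$ for every transcript with the prescribed lengths.
With probability at least $0.99$ no user deviates.
\end{proof}

\paragraph{Controlling Queries by Pairwise Correlations.}
Given a null distribution $P_\emptyset$, write $\ol P=P/P_\emptyset$ and $\ip{f,g}=P_\emptyset[fg]$, with norm $\|\cdot\|$.
The following is the second-moment case of the tensor-power argument of \cite{BBHLS21}.

\begin{fact}\label{fact:corr}
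Let $(P_u)$ be a family of distributions and let $u,u'$ be independent draws from a prior. For every $\phi$,
\[
\E_u\big|P_u[\phi]-P_\emptyset[\phi]\big|\le\|\phi\|\cdot\Big(\E_{u,u'}\big(\ip{\ol P_u,\ol P_{u'}}-1\big)^2\Big)^{1/4}.
\]
\end{fact}
\begin{proof}
The square of the left side is at most
\[
\E_u\ip{\ol P_u-1,\phi}^2=\Big\langle\E_u(\ol P_u-1)^{\otimes2},\phi^{\otimes2}\Big\rangle\le\|\phi\|^2\,\Big\|\E_u(\ol P_u-1)^{\otimes2}\Big\|.
\]
The square of the last norm equals $\E_{u,u'}(\ip{\ol P_u,\ol P_{u'}}-1)^2$.
\end{proof}

\section{Hidden Links Imply Bounds on Rounds}\label{sec:chain}

In this section we show that a private protocol opens at most one lock per round.

\begin{definition}[Lock]
A \emph{lock} consists of a finite key set $\calK$, a null distribution $P_\emptyset$ on a finite set $\calZ$, and a distribution $P_u$ on $\calZ$ for each $u\in\calK^2$.
It is \emph{$(\eps,\eta)$-hiding} if every $\eps$-flat $\phi$ satisfies
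\[
\E_{u\sim\calK^2}\big|P_u[\phi]-P_\emptyset[\phi]\big|\le\eta\,P_\emptyset[\phi].
\]
\end{definition}

\begin{definition}[Chain]\label{def:chain}
Fix a lock and a partition of $[L]$ into \emph{types}, none of which contains two consecutive integers.
Draw independent uniform keys $a=(a_1,\ldots,a_L)$, common to all users.
Each user draws a type $I$ from a fixed distribution, which may depend on the user.
Its sample is $(I,(z_j)_{j\in I})$, where $z_1=a_1$ and, independently, $z_j\sim P_{(a_{j-1},a_j)}$ for $j\ge2$.
We call $z_j$ the $j$-th \emph{link}.
\end{definition}

\begin{theorem}[One Key per Round]\label{thm:chain}
Run an $\eps$-locally private protocol with $n$ users and $R<L$ rounds on a chain whose lock is $(\eps,\eta)$-hiding, and let $\pi$ be the transcript.
Then $(a,\pi)$ is within total variation distance $2nRL\eta$ of a pair $(a,\tilde\pi)$ in which $\tilde\pi$ is independent of $(a_{R+1},\ldots,a_L)$.
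\end{theorem}

\begin{proof}
We may assume $L\eta\le1$.
For a given user, let $D$ be the distribution of its sample given the keys.
Let $D_r$ be obtained from $D$ by drawing every link $j>r$ from $P_\emptyset$.
Then $D_r$ depends only on $a_1,\ldots,a_r$.

Generate $\tilde\pi$ round by round, using the rule of Fact~\ref{fact:kernel} with $D_r$ in place of $D$ in round $r$.
By induction, the first $r$ rounds of $\tilde\pi$ are generated from $a_1,\ldots,a_r$ and fresh randomness.
This gives the stated independence.

The distance between $(a,\pi)$ and $(a,\tilde\pi)$ is at most the sum, over rounds $r$ and users $i$, of the expected distance between the two rules for user $i$ in round $r$.
Here the expectation is over $a$ and the first $r-1$ rounds $\tilde\pi_{<r}$ of $\tilde\pi$.
We will bound each of these $nR$ terms by $2L\eta$.

Fix $r$ and $i$, and let $\phi_m,\psi$ be as in Fact~\ref{fact:kernel}.
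These functions are determined by $\tilde\pi_{<r}$.
For nonnegative nonzero vectors $v,v'$, we have $\big\|v/\|v\|_1-v'/\|v'\|_1\big\|_1\le2\|v-v'\|_1/\|v'\|_1$.
So the total variation distance between the two rules is at most
\begin{equation}\label{eq:rule}
\frac{\sum_m|D[\phi_m]-D_r[\phi_m]|}{D_r[\psi]}
\le\sum_{I}\frac{\sum_m|D^I[\phi_m]-D_r^I[\phi_m]|}{D_r^I[\psi]},
\end{equation}
where $D^I$ and $D^I_r$ are the distributions of a sample of type $I$.
The inequality holds because $D$ and $D_r$ are mixtures of these with the same weights.

Fix a type $I$.
Condition on $a_1,\ldots,a_{r-1}$ and $\tilde\pi_{<r}$, and also on $a_r$ if $r\in I$.
This determines $D^I_r$ and all the $\phi_m$.
Consider the pairs $(a_{j-1},a_j)$ with $j\in I$ and $j>r$.
They involve disjoint keys, since $I$ has no consecutive elements.
They involve $a_r$ only if $r+1\in I$, and in that case we have not conditioned on $a_r$.
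Hence they are still independent and uniform.
We use the following claim about independent locks.

\begin{claim}\label{claim:many}
Suppose $J\eta\le1$ and $\phi$ is $\eps$-flat on $\calZ^J$.
For independent uniform $u_1,\ldots,u_J\in\calK^2$,
\[
\E\big|(P_{u_1}\otimes\cdots\otimes P_{u_J})[\phi]-P_\emptyset^{\otimes J}[\phi]\big|\le2J\eta\,P_\emptyset^{\otimes J}[\phi].
\]
\end{claim}

Apply the claim to each nonzero $\phi_m$, after averaging it over the links $j\le r$.
This gives $\E|D^I[\phi_m]-D^I_r[\phi_m]|\le2|I|\eta\,D^I_r[\phi_m]$.
Since $\sum_m\phi_m=\psi$, the term of \eqref{eq:rule} indexed by $I$ has expectation at most $2|I|\eta$.
The types partition $[L]$, so the total is at most $2L\eta$.
\end{proof}

It remains to prove the claim.

\begin{proof}[Proof of Claim~\ref{claim:many}]
Let $H_j$ be the expectation of $\phi$ when its first $j$ arguments are drawn from $P_{u_1},\ldots,P_{u_j}$ and the others from $P_\emptyset$.
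Averaging $\phi$ over all arguments but the $j$-th leaves an $\eps$-flat function that does not depend on $u_j$.
Hence $\E_{u_j}|H_j-H_{j-1}|\le\eta H_{j-1}$.
It follows that $\E H_j\le(1+\eta)^jH_0$, and so $\E|H_J-H_0|\le((1+\eta)^J-1)H_0\le2J\eta H_0$.
\end{proof}

\section{Specialization to General Convex Losses}\label{sec:general}

We now prove Theorem~\ref{thm:main}.
We build a lock, turn each sample into a convex set, and take the loss to be a function of the distance to that set.

\subsection{The List Lock}

Let $\calK=\{\pm1/\sqrt h\}^h$.
Under $P_\emptyset$, draw a list of $N$ independent uniform pairs from $\calK^2$.
Under $P_u$, draw such a list and overwrite a uniformly random entry with $u$.
We call the other entries \emph{decoys}.

\begin{lemma}\label{lem:list}
The list lock is $(\eps,\sqrt{2\eps/N})$-hiding for every $\eps$.
\end{lemma}
\begin{proof}
Let $\phi$ be $\eps$-flat, scaled so that $P_\emptyset[\phi]=1$.
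Let $T$ be the distribution with density $\phi$ relative to $P_\emptyset$, and let $T_i$ be the law of its $i$-th entry.
Write $U$ for the uniform distribution on $\calK^2$.
Since $\phi\le e^\eps$ and $P_\emptyset$ is a product distribution,
\[
\sum_{i=1}^N\KL(T_i\,\|\,U)\le\KL(T\,\|\,P_\emptyset)\le\eps.
\]
Also $P_u[\phi]=\frac1N\sum_iT_i(u)/U(u)$.
By Pinsker's inequality and concavity of the square root,
\[
\E_u|P_u[\phi]-1|\le\frac1N\sum_i\|T_i-U\|_1\le\sqrt{2\eps/N}.\qedhere
\]
\end{proof}

\subsection{From Samples to Convex Sets}

Use two types, the odd and the even elements of $[L]$, each with probability $1/2$.
Write $w=(w_1,\ldots,w_L)$ with $w_j\in\R^h$.
Any leftover coordinates of $\R^d$ are unconstrained.
Fix parameters $t\in(0,1]$ and $\delta>0$.
For a sample $x=(I,(z_j)_{j\in I})$, let $\calC(x)$ be the set of $w$ that satisfy
\begin{align*}
\ip{w_1,z_1}&\ge t&&\text{if }1\in I,\\
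\ip{w_{j-1},g}-\ip{w_j,g'}&\le\delta&&\text{for all }j\in I\setminus\{1\}\text{ and all entries }(g,g')\text{ of }z_j.
\end{align*}
Different links of one sample constrain disjoint blocks.
So $\calC(x)$ contains the point $(tz_1,0,\ldots,0)$ if $1\in I$, and contains $0$ otherwise.
In particular $\dist(w,\calC(x))\le2$ on $B_d$.

Our three losses are
\[
\ell_1=\dist(w,\calC(x)),\qquad
\ell_2=\tfrac14\dist(w,\calC(x))^2,\qquad
\ell_3=\ell_2+\tfrac\mu2\|w\|^2.
\]
They do not depend on the keys.
The gradient of $\ell_2$ is half the difference between $w$ and its projection onto $\calC(x)$, so it is $\frac12$-Lipschitz and has norm at most $1$ on $B_d$.
Thus the losses belong to the three classes of Theorem~\ref{thm:main}.
Let $F_1,F_2,F_3$ be their expectations.

For $w\in B_d$, put $\tau_j=\ip{w_j,a_j}$, and define the violations
\[
\Delta_1=(t-\tau_1)_+,\qquad\Delta_j=(\tau_{j-1}-\tau_j-\delta)_+\quad(j\ge2).
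\]
The next lemma says that the real constraints are always present and that the decoys rarely matter.

\begin{lemma}\label{lem:sandwich}
Fix the keys and a type $I$, and let $x$ be a sample of type $I$.
\begin{enumerate}
\item For every $w$, always,
$\ \dist(w,\calC(x))^2\ge\Ind[1\in I]\,\Delta_1^2+\frac12\sum_{j\in I\setminus\{1\}}\Delta_j^2$.
\item For $s\in(0,1]^L$, let $w^s=(s_1a_1,\ldots,s_La_L)$.
Except with probability $\beta=NL\exp\big(-h\delta^2/(4\|s\|_\infty^2)\big)$,
\[
\dist(w^s,\calC(x))^2\le\Ind[1\in I]\,(t-s_1)^2+\tfrac12\sum_{j\in I\setminus\{1\}}(s_{j-1}-s_j)^2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The list $z_j$ contains $(a_{j-1},a_j)$.
The resulting constraints for $j\in I$ have pairwise orthogonal normals, of length $1$ for $j=1$ and $\sqrt2$ otherwise.
This gives part 1.

For part 2, modify $s$ to $s'$ as follows.
For each $j\in I\setminus\{1\}$, replace both $s_{j-1}$ and $s_j$ by their mean.
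If $1\in I$, replace $s_1$ by $t$.
Then $\|w^s-w^{s'}\|^2$ is the claimed bound, and $w^{s'}$ satisfies the real constraints.
For a decoy $(g,g')$ of link $j$, the left side of its constraint is $s'_j(\ip{a_{j-1},g}-\ip{a_j,g'})$.
This is a sum of $2h$ independent signs with coefficients at most $\|s\|_\infty/h$.
Apply Hoeffding's inequality and a union bound over at most $NL$ decoys.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $L=R+1\le2R$, $h=\lfloor d/L\rfloor$, $\eps=b+\ln(100n)$ and $N=\lceil10^5(nRL)^2\eps\rceil$.
Then $\log N=O(\Lambda)$ and $2nRL\sqrt{2\eps/N}\le0.01$.

By Fact~\ref{fact:budget}, Theorem~\ref{thm:chain} and Lemma~\ref{lem:list}, the output $\hat w\in B_d$ is independent of $a_L$ up to total variation distance $0.02$.
From now on, $\tau_j$ and $\Delta_j$ refer to $\hat w$.
Hoeffding's inequality gives, for every $\theta>0$,
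\begin{equation}\label{eq:last}
\Pr[\tau_L>\theta]\le0.02+e^{-h\theta^2/2}.
\end{equation}
We will show that the excess loss is at least $\alpha$ with probability at least $0.97$ over the keys and the protocol.
Some fixed choice of keys then gives the required distribution.

\medskip\noindent\emph{Parts 1 and 2.}
Take $t=1/\sqrt L$, $\delta=t/(4L)$ and $s=(t,\ldots,t)$, so that $\|w^s\|=1$.
The assumption on $d$ ensures that
\[
\beta=NLe^{-h/(64L^2)}\le\frac{1}{200L^2},\qquad e^{-ht^2/32}\le0.01.
\]
By Lemma~\ref{lem:sandwich}, $w^s\in\calC(x)$ except with probability $\beta$.
Hence $F_1(w^s)\le2\beta$ and $F_2(w^s)\le\beta$.

By \eqref{eq:last}, $\tau_L\le t/4$ with probability at least $0.97$.
In that case
\[
\sum_{j=1}^L\Delta_j\ge t-\tau_L-L\delta\ge\frac t2,
\qquad\text{and so}\qquad
\sum_{j=1}^L\Delta_j^2\ge\frac{t^2}{4L}=\frac1{4L^2}.
\]
Average part 1 of Lemma~\ref{lem:sandwich} over the two types, using $\sqrt A+\sqrt B\ge\sqrt{A+B}$ for $F_1$.
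We obtain
\[
F_1(\hat w)\ge\frac{1}{2\sqrt2}\cdot\frac1{2L}\ge\frac1{6L},\qquad
F_2(\hat w)\ge\frac1{16}\cdot\frac1{4L^2}=\frac1{64L^2}.
\]
The excess losses are therefore at least $\frac1{7L}\ge\frac1{14R}$ and $\frac1{100L^2}\ge\frac1{400R^2}$.

\medskip\noindent\emph{Part 3.}
Define $\vartheta>0$ by $\cosh\vartheta=1+4\mu$, so that $\vartheta\le\sqrt{8\mu}$.
Let
\[
s_j=\frac1{4\sqrt L}\cdot\frac{\cosh(\vartheta(L+\frac12-j))}{\cosh(\vartheta(L-\frac12))},
\qquad t=s_1+\tfrac12(s_1-s_2)+4\mu s_1,
\qquad\delta=\frac\alpha L.
\]
The sequence $s_1,\ldots,s_L$ is positive and decreasing, with $\|s\|\le1/4$ and $s_1\le t\le1$.
Also $s_L\ge s_1e^{-\vartheta R}$, which gives $\mu s_L^2\ge16\alpha$.

Consider the differentiable, $\mu$-strongly convex function
\[
G(\tau)=\tfrac18(t-\tau_1)_+^2+\tfrac1{16}\sum_{j=2}^L(\tau_{j-1}-\tau_j)_+^2+\tfrac\mu2\|\tau\|^2.
\]
Its gradient vanishes at $s$.
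In the first coordinate this is the definition of $t$.
In the others it is the recurrence $s_{j-1}+s_{j+1}=(2+8\mu)s_j$, where the formula for $s_j$ gives $s_{L+1}=s_L$.

The assumption on $d$ ensures that $\beta\le\alpha/2$ and $e^{-hs_L^2/8}\le0.01$.
Since $\ell_2\le1$ on $B_d$, part 2 of Lemma~\ref{lem:sandwich} gives $F_3(w^s)\le G(s)+\alpha/2$.

Next, $(v-\delta)_+^2\ge v_+^2-4\delta$ for $v\le2$, and $\|\hat w\|^2\ge\|\tau\|^2$.
So part 1 of Lemma~\ref{lem:sandwich} gives $F_3(\hat w)\ge G(\tau)-\delta L/4\ge G(\tau)-\alpha/2$.
By \eqref{eq:last}, $\tau_L\le s_L/2$ with probability at least $0.97$.
In that case strong convexity gives
\[
G(\tau)-G(s)\ge\tfrac\mu2(s_L-\tau_L)^2\ge\tfrac18\mu s_L^2\ge2\alpha.
\]
Combining the three bounds, $F_3(\hat w)-F_3(w^s)\ge\alpha$.
\end{proof}

\section{Specialization to Linear Models}\label{sec:linear}

We now prove Theorem~\ref{thm:linear}, using a lock whose sample is a single linear constraint.

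\subsection{The Low-Degree Lock}

Let $Q\ge4$ be a power of two, let $s=Q/2$, and let $k\le Q$ and $M\ge2Q^3$ be positive integers.
List the elements of $\F_Q$ as $\omega_1,\ldots,\omega_Q$.
Define $\chi:\F_Q\to\{-1,0,1\}$ by $\chi(0)=1$, $\chi(1)=-1$, and $\chi=0$ elsewhere.
Let $\nu$ be the law of $\chi$ at a uniform point.
It is symmetric, and gives each of its three values probability at least $1/Q$.

A key is an $s\times M$ array $a$ with exactly one nonzero entry in each row, equal to $\pm1$.
We call the positions of these entries the \emph{hidden cells}.
A sample is a pair $(Z,Z')$ of $s\times M$ arrays.
\begin{itemize}
\item Under $P_\emptyset$, all entries are independent with law $\nu$.
\item Under $P_{(a,a')}$, first draw from $P_\emptyset$ and draw a uniform polynomial $f$ over $\F_Q$ of degree less than $k$.
In row $i$ of $Z$, overwrite the hidden cell of $a$ with $\chi(f(\omega_i))$ times the sign of $a$ there.
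In row $i$ of $Z'$, overwrite the hidden cell of $a'$ with $\chi(f(\omega_{s+i}))$ times the sign of $a'$ there.
\end{itemize}

\begin{lemma}\label{lem:rs}
This lock has the following properties.
\begin{enumerate}
\item It is $\big(\eps,\,e^{\eps/2}(Q^3/M)^{k/4}\big)$-hiding for every $\eps$.
\item Under $P_{(a,a')}$, we always have $|\ip{a,Z}-\ip{a',Z'}|\le2k$.
\item The event $f=0$ has probability $Q^{-k}$.
Conditioned on it, $(Z-a,Z'-a')$ has the same law as its negation.
\end{enumerate}
\end{lemma}
\begin{proof}
For part 1, let $u,u'$ be independent uniform key pairs.
Let $S$ be the set of cells of $(Z,Z')$ that are hidden for both.
Each of the $Q$ rows contributes a cell to $S$ independently with probability $1/M$.

The density $\ol P_u$ depends only on the hidden cells of $u$, and the cells are independent under $P_\emptyset$.
So $\ip{\ol P_u,\ol P_{u'}}$ equals the inner product of the relative densities of the marginals of $P_u$ and $P_{u'}$ on $S$.

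If $|S|\le k$, both marginals equal $\nu^{\otimes S}$, because any $k$ values of $f$ are independent and uniform and $\nu$ is symmetric.
The inner product is then $1$.
In general, each of the two densities has mean $1$ and is at most $Q^{|S|}$, so the inner product lies in $[0,Q^{|S|}]$.
Therefore
\[
\E_{u,u'}\big(\ip{\ol P_u,\ol P_{u'}}-1\big)^2\le\sum_{i>k}\binom QiM^{-i}Q^{2i}\le\sum_{i>k}\Big(\frac{Q^3}M\Big)^i\le\Big(\frac{Q^3}M\Big)^k.
\]
An $\eps$-flat function satisfies $\|\phi\|\le e^{\eps/2}P_\emptyset[\phi]$, so Fact~\ref{fact:corr} gives part 1.

For part 2, we have
\[
\ip{a,Z}-\ip{a',Z'}=\sum_{i\le s}\chi(f(\omega_i))-\sum_{i>s}\chi(f(\omega_i)).
\]
If $f$ is constant, the two sums cancel.
Otherwise $f$ takes each of the values $0$ and $1$ fewer than $k$ times.

For part 3, when $f=0$ the arrays agree with the keys on the hidden cells.
The other cells are independent and symmetric.
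\end{proof}

\subsection{Proof of the Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Put $\lambda=\log_2(1/\gamma)$ and $L=R+5$.
Let $Q$ be the power of two in $[16\lambda L,32\lambda L)$, and set
\[
k=\lfloor\lambda/\log_2Q\rfloor-5,\qquad M=Q^{k+3}.
\]
Since $\gamma\le c$ and $R\le\gamma^{-c}$, we have $\log_2Q\le\lambda/12$.
Hence
\begin{equation}\label{eq:params}
k\ge\frac{\lambda}{2\log_2Q}\ge6,\qquad s\ge8kL,\qquad Q^{k+5}\le1/\gamma.
\end{equation}

\medskip\noindent\emph{The distribution.}
Use the chain whose types are the singletons $\{j\}$, chosen uniformly.
Write $w=(w_0,w_1,\ldots,w_L)$ with $w_0\in\R$ and $w_j\in\R^{s\times M}$.
This takes $1+LsM\le Q^{k+5}\le d$ coordinates, and the examples will be zero in the others.
From a sample of the chain, form a vector $\xi$ as follows.
\begin{itemize}
\item For link $1$, toss a fair coin, and choose $\xi$ so that $\ip{w,\xi}$ is either $w_0$ or $\ip{w_1,a_1}-w_0$.
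\item For link $j\ge2$ with value $(Z,Z')$, choose $\xi$ so that $\ip{w,\xi}=w_0/L-\ip{w_{j-1},Z}+\ip{w_j,Z'}$.
\end{itemize}
In both cases $\|\xi\|^2\le2QM$.
The labeled example is $(y\xi/\sqrt{2QM},\,y)$ for an independent uniform sign $y$.
A user can form this example from its sample of the chain using private coins.
So an $\eps$-locally private protocol for the examples is also one for the chain.

\medskip\noindent\emph{The margin.}
Let $w^*=(\frac12,\frac{a_1}{s},\ldots,\frac{a_L}{s})$, so that $\|w^*\|^2=\frac14+\frac Ls\le1$.
For link $1$, $\ip{w^*,\xi}=\frac12$.
For the other links, part 2 of Lemma~\ref{lem:rs} gives $\ip{w^*,\xi}\ge\frac1{2L}-\frac{2k}s\ge\frac1{4L}$.
By \eqref{eq:params}, the margin is at least
\[
\frac1{4L\sqrt{2QM}}\ge Q^{-(k+5)}\ge\gamma.
\]

\medskip\noindent\emph{Accurate halfspaces correlate with every key.}
Let $\tau_j=\ip{w_j,a_j}$, and suppose $\tau_j\le0$ for some $j$.
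Then one of the quantities
\[
w_0,\qquad\tau_1-w_0,\qquad w_0/L-\tau_{j-1}+\tau_j\quad(2\le j\le L)
\]
is nonpositive.
Indeed, if all were positive, induction would give $\tau_j>w_0(1-(j-1)/L)>0$ for every $j$.

If one of the first two quantities is nonpositive, then $\Pr[\ip{w,\xi}\le0]\ge\frac1{2L}$.
Otherwise take a link $j\ge2$ whose quantity is nonpositive.
Given that link and $f=0$, part 3 of Lemma~\ref{lem:rs} shows that $\ip{w,\xi}$ is symmetric about that quantity.
So $\Pr[\ip{w,\xi}\le0]\ge\frac{Q^{-k}}{2L}$.

When $\ip{w,\xi}\le0$, the example is misclassified with probability at least $\frac12$ over $y$.
In all cases, $w$ has error at least $Q^{-k}/(4L)\ge Q^{-(k+1)}\ge\gamma$.

\medskip\noindent\emph{The protocol misses the last keys.}
Let $\eps=b+\ln(100n)$.
By Lemma~\ref{lem:rs}, the lock is $(\eps,\eta)$-hiding with $\eta=e^{\eps/2}Q^{-k^2/4}$.
By \eqref{eq:params},
\[
\log_2Q^{k^2/4-2}\ge\frac{k^2}8\log_2Q\ge\frac{\lambda^2}{32\log_2Q}.
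\]
Since $\log Q=O(\log(R\lambda))$, the hypothesis on $b+\log n$ gives $ne^{\eps/2}\le Q^{k^2/4-2}$.
Also $200RL\le Q^2$, so $2nRL\eta\le0.01$.

By Fact~\ref{fact:budget} and Theorem~\ref{thm:chain}, up to total variation distance $0.02$, the output $\hat w$ is independent of $(a_{R+1},\ldots,a_{R+5})$.
Given such an output, $\tau_{R+1},\ldots,\tau_{R+5}$ are independent and symmetric.
They are all positive with probability at most $2^{-5}$.
So $\hat w$ has error at least $\gamma$ with probability at least $1-0.02-2^{-5}>0.9$.
Fixing the keys completes the proof.
\end{proof}

\section{Example Applications}\label{sec:apps}

\subsection{Statistical Queries}

An $R$-round statistical query algorithm submits $R$ batches of functions $\phi$ with values in $[0,1]$.
After each batch it receives every $D[\phi]$ up to an adversarial error $\zeta$.

\begin{corollary}
Consider $R$-round algorithms making $q$ queries with tolerance $\zeta$.
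Take $b=1$ and $n=\lceil Cq\zeta^{-2}\log(2q)\rceil$.
Under the hypotheses of Theorem~\ref{thm:main}, no such algorithm reaches excess loss below $\alpha$ with probability $1/2$ on every distribution.
Under those of Theorem~\ref{thm:linear}, none outputs a halfspace of error below $\gamma$ with probability $1/2$ on every distribution with margin $\gamma$.
\end{corollary}
\begin{proof}
Answer each query $\phi$ by averaging the bits of $O(\zeta^{-2}\log(2q))$ fresh users, each of whom sends $1$ with probability $\phi(x)$.
With probability $0.99$ all answers are valid.
This yields an $R$-round $1$-bit protocol that succeeds with probability at least $0.49$.
\end{proof}

\subsection{Hinge Loss}

\begin{corollary}\label{cor:hinge}
Under the hypotheses of Theorem~\ref{thm:linear}, every protocol has, on some distribution, excess loss at least $\gamma^2$ with probability at least $0.9$ for the hinge loss $\ell(w;(x,y))=(\gamma-y\ip{w,x})_+$.
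\end{corollary}
\begin{proof}
On a distribution with margin $\gamma$ the minimum is $0$.
Each misclassified example costs at least $\gamma$.
\end{proof}

\paragraph{Comparison with upper bounds.}
By Fact~\ref{fact:upper}, $O(\gamma^{-2})$ rounds and $\poly(d/\gamma)$ users reach excess hinge loss below $\gamma^2$.
So for $d=\lceil1/\gamma\rceil$, constant privacy, and a large enough polynomial number of users, the round complexity is $\gamma^{-\Theta(1)}$.
Any protocol with polylogarithmically many rounds and constant budget needs $\gamma^{-\Omega(\log(1/\gamma)/\log\log(1/\gamma))}$ users.
We do not know whether quasi-polynomially many users suffice for polylogarithmically many rounds.

\subsection{Two Machines with Unrestricted Messages}

Suppose that two machines hold functions $f_1$ and $f_2$ from one of our three classes, and wish to minimize $\frac12(f_1+f_2)$ over $B_d$.

\begin{corollary}
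Let $\alpha$ and $d$ be as in the corresponding part of Theorem~\ref{thm:main}, with $n=2$.
For every $R$-round $b$-bit protocol, there are $f_1,f_2$ on which the output has excess loss at least $\alpha$ with probability at least $0.9$.
\end{corollary}
\begin{proof}
Give the first machine the loss of one sample of odd type, and the second the loss of one sample of even type.
Theorem~\ref{thm:chain} allows users with fixed types, so \eqref{eq:last} still holds.
The lower bounds on the loss of $\hat w$ used only part 1 of Lemma~\ref{lem:sandwich}, which holds for every sample.
The upper bounds on the loss of $w^s$ hold for both samples except with probability $2\beta\le0.01$.
Fix the keys and the two samples by averaging.
\end{proof}

\paragraph{Comparison with prior work.}
This gives the rates of \cite{AS15} in the smooth cases with no assumption on how iterates are formed, and with up to $\exp(d^c)$ bits of communication when $d$ is a large enough polynomial in $1/\alpha$.
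Their hard functions for those cases are quadratics.
No statement of this kind can hold for quadratics, since a machine can send an approximation of its Hessian in one round.

\appendix

\section{The Matching Upper Bounds}\label{app:upper}

For completeness we derive Fact~\ref{fact:upper}.
The ingredients are known; see \cite{STU17,FGV17} for closely related statements.
We use the following result of Devolder, Glineur and Nesterov \cite{DGN14}.

\begin{fact}\label{fact:dgn}
Let $F$ be convex with $H$-Lipschitz gradient, and let $w^*$ minimize $F$ on $B_d$.
Suppose that gradients at points of $B_d$ are available with Euclidean error at most $\zeta$.
Started at $w^{(0)}\in B_d$, the fast gradient method uses $R$ gradients and reaches excess loss $O(H\|w^{(0)}-w^*\|^2/R^2+R\zeta)$.
\end{fact}

\begin{proof}[Proof of Fact~\ref{fact:upper}]
To estimate one coordinate of a gradient, fresh users compute that coordinate $g\in[-2,2]$ of their own gradients, and send $1$ with probability $\frac12+\frac{\eps g}{16}$.
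This is $\eps$-locally private.
With $\poly(dR/(\eps\zeta))$ users in total, all $R$ gradients have error at most $\zeta$ with probability $0.9$, and each costs one round.

The smooth case now follows from Fact~\ref{fact:dgn} with $\zeta=c\alpha/R$.
In the strongly convex case, $\|w^{(0)}-w^*\|^2$ is at most $2/\mu$ times the current excess loss.
So $O(\mu^{-1/2})$ rounds with $\zeta=c\alpha\sqrt\mu$ halve any excess loss above $\alpha$, and we restart $O(\log(1/\alpha))$ times.
In the Lipschitz case, each user replaces its loss by the Moreau envelope $\min_v\{\ell(v;x)+\|v-w\|^2/(2\alpha)\}$, as in Nesterov's smoothing method \cite{Nes05}.
The envelope is within $\alpha/2$ of the loss, is $1$-Lipschitz, and has $(1/\alpha)$-Lipschitz gradient.
Hence $O(1/\alpha)$ rounds suffice.
\end{proof}

\end{document}
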